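\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Metric duality for John domains and Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in every dimension the complement of a bounded domain, regarded as an abstract metric space, determines whether the domain is John, whether it is a Sobolev extension domain, and which Sobolev--Poincar\'e inequalities it supports. No topological or separation hypothesis is needed. Generalized John domains are characterized by an explicit filling condition on the complement.

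The main theorem states that a bi-Lipschitz map between the complements of two domains induces an isomorphism of their Sobolev spaces modulo the extendable functions, even when the domains are not homeomorphic. At the conformal exponent a power quasisymmetry suffices. In particular, Sobolev removability and the NED property of a compact set do not depend on how the set is placed in $\R^n$.
\end{abstract}

\maketitle

\section{Introduction and main results}

A bounded domain $\Omega\subset\R^n$, $n\ge2$, is a \emph{John domain} if there is a constant $c$ such that any two points $x_1,x_2\in\Omega$ can be joined by a curve $\gamma\subset\Omega$ with
\begin{equation}\label{eq:john}
\min_{i=1,2}|x-x_i|\le c\,\dist(x,\partial\Omega)\qquad\text{for all }x\in\gamma .
\end{equation}
Replacing the right-hand side by $\varphi(\dist(x,\partial\Omega))$ gives the generalized, or $(0,\varphi)$-John, domains. In the plane, N\"akki and V\"ais\"al\"a found that \eqref{eq:john} can be recognized from the outside.

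\begin{proposition}\cite[Theorem 4.5]{NV}\label{prop:NV}
A bounded simply connected planar domain is a John domain if and only if its complement is of bounded turning.
\end{proposition}

There is a parallel statement in analysis, due to Koskela, Rajala and Zhang \cite{KRZ}. For $1<p<2$, a bounded simply connected planar domain is a $W^{1,p}$-extension domain exactly when any two points $a,b$ of the complement can be joined there by a curve $\gamma$ with $\int_\gamma\dist(x,\partial\Omega)^{1-p}\,ds\le C|a-b|^{2-p}$.

In space the picture has been incomplete. V\"ais\"al\"a's metric duality theorem \cite{V97} matches local homological connectivity properties of an open set with those of its complement. Using it, Goldstein, Grochulska, Guo, Koskela and Nandi \cite{GGGKN} proved that $\Omega$ is $(0,\varphi)$-John if and only if the complementary domain is homologically $(n-2,\varphi)$-bounded turning. They assume that $H^1(\overline\Omega)=0$, that $\Omega$ is locally collared, and that it has the ball separation property of \cite{BK}. The last assumption is a condition on the inner geometry of $\Omega$, and an example in \cite{GGGKN} shows that it cannot be omitted. For Sobolev extension in higher dimensions, a necessary condition modelled on \cite{KRZ} was obtained in \cite{GRT}.

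These results leave open a basic question: does the complement alone determine such properties of a domain? We show that it does, for all bounded domains in all dimensions.

We begin with the John condition. Roughly speaking, a metric space is \emph{$(k,\varphi)$-fillable} if every discrete $k$-cycle can be swept away by simplices not much larger than its own, where the permitted size may vary in a Lipschitz manner from point to point. The definition, given in Section~\ref{sec:def}, involves only distances within the space.

\begin{theorem}\label{thm:john}
Let $\Omega\subset\R^n$ be a bounded domain. The following conditions are quantitatively equivalent:
\begin{itemize}
\item[1)] $\Omega$ is $(0,\varphi)$-John;
\item[2)] the metric space $\R^n\setminus\Omega$ is $(n-1,\varphi)$-fillable.
\end{itemize}
Moreover, if the complements of two bounded domains in $\R^n$ are quasisymmetrically equivalent and one of the domains is John, then so is the other, quantitatively.
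\end{theorem}

Informally, the link with Proposition~\ref{prop:NV} is this. Join two points $a,b$ of a planar complement by a very fine chain, and close it up by the single jump from $b$ to $a$. Sweeping this cycle away with simplices that are tiny outside a ball of radius $C|a-b|$ produces a fine chain from $a$ to $b$ within that ball.

Our main result is a duality theorem for Sobolev spaces. Let $L^{1,p}(\Omega)$ be the space of locally integrable functions with gradient in $L^p(\Omega)$. The cost of extending a function $u$ on $\Omega$ is
\[
[u]_p=\inf\{\|\nabla v\|_{L^p(\R^n)}: v\in L^{1,p}(\R^n),\ v|_\Omega=u\}\in[0,\infty].
\]

\begin{theorem}\label{thm:main}
Let $\Omega,\Omega'\subset\R^n$ be nonempty bounded open sets and let $f\colon\R^n\setminus\Omega\to\R^n\setminus\Omega'$ be a homeomorphism. Assume that either
\begin{itemize}
\item[(a)] $f$ is bi-Lipschitz and $1<p<\infty$, or
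\item[(b)] $f$ is power quasisymmetric and $p=n$.
\end{itemize}
Then there are linear operators $T\colon L^1_{\rm loc}(\Omega)\to C^\infty(\Omega')$ and $S\colon L^1_{\rm loc}(\Omega')\to C^\infty(\Omega)$, independent of $p$, such that
\begin{enumerate}
\item $\|\nabla Tu\|_{L^p(\Omega')}\le C\|\nabla u\|_{L^p(\Omega)}$;
\item $[Tu]_p\le C[u]_p$;
\item $[u-STu]_p\le C\|\nabla u\|_{L^p(\Omega)}$;
\item in case (a), $\|Tu\|_{L^s(\Omega')}\le C_s\|u\|_{L^s(\Omega)}$ for $1\le s<\infty$.
\end{enumerate}
The same estimates hold with $(\Omega,T)$ and $(\Omega',S)$ interchanged. The constants depend only on $n$, the exponents and the distortion of $f$. In particular, $T$ induces an isomorphism
\[
L^{1,p}(\Omega)\big/L^{1,p}(\R^n)|_{\Omega}\ \cong\ L^{1,p}(\Omega')\big/L^{1,p}(\R^n)|_{\Omega'} .
\]
\end{theorem}

If $\R^n\setminus\Omega$ is connected, or merely uniformly perfect, then (b) covers every quasisymmetric $f$. The map $f$ need not extend to a homeomorphism of $\R^n$. It may tie knots in the complement, or replace a round sphere by a wild one, so that $\Omega$ and $\Omega'$ have different fundamental groups. Thus no change of variables is available to transport functions.

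\begin{corollary}\label{cor:domains}
Let $\Omega,\Omega'$ be domains as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item $\Omega$ is a $W^{1,p}$-extension domain if and only if $\Omega'$ is.
\item In case (a), let $1\le s<\infty$ and $1/p-1/s\le1/n$. Then $\Omega$ supports the inequality $\inf_{c\in\R}\|u-c\|_s\le C\|\nabla u\|_p$ if and only if $\Omega'$ does.
\item In case (a), the variational Neumann eigenvalues satisfy $\mu_{2k}(\Omega')\ge c\,\mu_k(\Omega)$ with $c>0$ independent of $k\ge1$. In particular, the Neumann spectrum of $\Omega$ is discrete if and only if that of $\Omega'$ is.
\end{enumerate}
\end{corollary}

A compact set $E\subset\R^n$ is \emph{removable for $W^{1,p}$} if $|E|=0$ and $W^{1,p}(B\setminus E)=W^{1,p}(B)$ for one, equivalently every, open ball $B\supset E$. For $p=n$ these are the NED sets, the null sets for extremal distance that go back to Ahlfors and Beurling \cite{AB}; see \cite{VG}.

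\begin{corollary}\label{cor:removable}
Let $E\subset\R^n$ be compact and let $f\colon E\to\R^n$ be an embedding, defined on $E$ only. If $f$ is bi-Lipschitz and $E$ is removable for $W^{1,p}$, $1<p<\infty$, then so is $f(E)$. If $f$ is power quasisymmetric and $E$ is an NED set, then so is $f(E)$.
\end{corollary}

The study of properties preserved by maps defined only on a closed set is due to V\"ais\"al\"a. He treated porosity \cite{V87}, nowhere dense sets with uniform complement \cite{V88}, and joinability \cite{V97}. Related results are those of MacManus \cite{Mac} on quasim\"obius spheres and of Semmes \cite{Se} on sets of measure zero. Haj\l asz, Koskela and Tuominen \cite{HKT} proved that the extension property is preserved by bi-Lipschitz maps between the domains themselves. To our knowledge, its invariance under maps between the complements is new. We do not obtain a criterion for extension as explicit as the planar one in \cite{KRZ}, and we do not treat $p=1$ or $p=\infty$.

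The scheme of the proof of Theorem~\ref{thm:main} comes from Leray's proof of the Jordan separation theorem \cite[\S5]{De}: extend $f$ and $f^{-1}$ to maps that are not injective, and compare their composition with the identity. We let these extensions act on differential forms, after averaging them as in de Rham's regularization \cite{dR}. The work lies in bounding the resulting operators, and above all the homotopy operator, uniformly over all scales.

\subsection*{Notation and structure}
We write $X=\R^n\setminus\Omega$ and $\delta(x)=\dist(x,X)$, and we fix a Borel choice of a point $\hat x\in X$ nearest to $x$. The symbols $X'$, $\delta'(y)$ and $\hat y$ have the same meaning for $\Omega'$. The letter $d$ is reserved for the exterior derivative and $M$ for the Hardy--Littlewood maximal operator. A \emph{test form} is a smooth differential form with compact support. The relations $\lesssim$ and $\approx$ hide constants depending only on $n$, the exponents and the distortion of $f$. Two conditions involving $\varphi$ are \emph{quantitatively equivalent} if each implies the other with $\varphi$ replaced by $r\mapsto a\varphi(br)$, where $a$ and $b$ are constants.

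Section~\ref{sec:def} contains definitions and the facts that we quote. Theorem~\ref{thm:john} is proved in Section~\ref{sec:john}. Theorem~\ref{thm:main} and its corollaries are proved, independently, in Section~\ref{sec:main}. An elementary lemma on quasisymmetric maps is deferred to the Appendix.

\section{Preliminaries and definitions}\label{sec:def}

Throughout, $\varphi\colon[0,\infty)\to[0,\infty)$ is continuous and increasing, with $\varphi(0)=0$ and $\varphi(r)\ge r$. Homology has integer coefficients.

\subsubsection*{Fillability}
Let $X$ be an unbounded metric space. A \emph{$k$-simplex} of $X$ is a tuple $\sigma=(a_0,\dots,a_k)$ of points of $X$. Chains are finite integer combinations of simplices, with the usual boundary operator. A \emph{mesh} is a $1$-Lipschitz function $m\colon X\to(0,\infty)$. A simplex is
\[
\text{\emph{$m$-small} if }\diam\sigma<\min_\sigma m,\qquad
\text{\emph{$(m,\varphi)$-small} if }\varphi(\diam\sigma)<\min_\sigma m .
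\]
A chain is small if all its simplices are. We call $X$ \emph{$(k,\varphi)$-fillable} if, for every mesh $m$, every $(m,\varphi)$-small $k$-cycle $z$ and every bounded set $B\subset X$, there is an $m$-small $(k+1)$-chain $w$ such that $z-\partial w$ has no vertex in $B$.

If $X\subset\R^n$, a chain $z$ of $X$ spans an affine singular chain in $\R^n$, which we denote by $\bar z$.

\subsubsection*{Winding numbers}
We use Alexander duality in the following form; see \cite{Mu}.

\begin{lemma}\label{lem:alexander}
Let $K\subset\R^n$ be compact. Assigning to a singular cycle its winding numbers about the points of $K$ gives an isomorphism of $H_{n-1}(\R^n\setminus K)$ onto the group of locally constant functions $K\to\mathbb Z$.
\end{lemma}

\subsubsection*{Quasisymmetric maps}
A homeomorphism $f\colon X\to X'$ is \emph{$\eta$-quasisymmetric}, for a homeomorphism $\eta$ of $[0,\infty)$, if
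\[
\frac{|f(a)-f(b)|}{|f(a)-f(b')|}\le\eta\Big(\frac{|a-b|}{|a-b'|}\Big)\qquad\text{whenever }a\ne b'.
\]
It is \emph{power quasisymmetric} if one can take $\eta(t)=C\max\{t^\alpha,t^{1/\alpha}\}$ with $0<\alpha\le1$. On a uniformly perfect space this is always possible \cite[Theorem 11.3]{He}. Such a map acts on scales as well as on points.

\begin{lemma}\label{lem:scale}
Let $f\colon X\to X'$ be power quasisymmetric with exponent $\alpha$. There is a continuous $\lambda\colon X\times(0,\infty)\to(0,\infty)$ such that, for distinct $a,b\in X$, $r>0$ and $t\ge1$,
\begin{enumerate}
\item[(i)] $\lambda(a,|a-b|)\approx|f(a)-f(b)|$;
\item[(ii)] $t^\alpha\le\lambda(a,tr)/\lambda(a,r)\le t^{1/\alpha}$;
\item[(iii)] $\lambda(a,r)\approx\lambda(b,r)$ if $|a-b|\le r$.
\end{enumerate}
If $\lambda'(f(a),\cdot)$ denotes the inverse of $\lambda(a,\cdot)$, then $\lambda'$ has the same properties with respect to $g=f^{-1}$. For bi-Lipschitz $f$ we may, and do, take $\lambda(a,r)=r$.
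\end{lemma}

We shall often use the following consequence. Suppose that $\rho\approx\lambda(a,r)$, that $b\in X'$ satisfies $|b-f(a)|\lesssim\rho$, and that $0<t\lesssim\rho$. Then $\lambda'(b,\rho)\approx r$, and so
\begin{equation}\label{eq:inverse}
|g(b)-a|\lesssim r,\qquad (t/\rho)^{1/\alpha}\lesssim\frac{\lambda'(b,t)}{r}\lesssim(t/\rho)^{\alpha}.
\end{equation}

\subsubsection*{Extension domains}
Let $1<p<\infty$. A domain is a \emph{$W^{1,p}$-extension domain} if it admits a bounded extension operator $W^{1,p}(\Omega)\to W^{1,p}(\R^n)$. For a bounded domain this is equivalent to the inequality $[u]_p\le C\|\nabla u\|_p$ on $L^{1,p}(\Omega)$, by Herron and Koskela \cite{HK}. The boundary of an extension domain has measure zero \cite{HKT}.

The next lemma follows from weak compactness and the Poincar\'e inequality on large balls.

\begin{lemma}\label{lem:limit}
Let $w_\eps\in L^{1,p}(\R^n)$ satisfy $\|\nabla w_\eps\|_p\le A$ for $\eps>0$. Suppose that on each compact subset of $\Omega$ we have $w_\eps=w$ for all sufficiently small $\eps$. Then $[w]_p\le A$.
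\end{lemma}

\section{Proof of Theorem \ref{thm:john}}\label{sec:john}

Given a singular chain in $\R^n$, subdivide it barycentrically $N$ times and replace each piece with vertices $x_0,\dots,x_k$ by $(\hat x_0,\dots,\hat x_k)$. This defines a chain map $P_N$ from singular chains to chains of $X$.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:john}}]
$1)\Rightarrow2)$: Let $m$ be a mesh, extended to a positive $1$-Lipschitz function on $\R^n$. Let $z$ be an $(m,22\varphi)$-small $(n-1)$-cycle and let $B\subset X$ be bounded. The set $K=\{m\le10\delta\}$ is a compact subset of $\Omega$. If $x$ lies on a John curve joining $x_1,x_2\in K$, and $x_i$ is the endpoint nearer to $x$, then
\[
m(x)\le10\delta(x_i)+|x-x_i|\le10\delta(x)+11|x-x_i|\le21\varphi(\delta(x)).
\]
If $x$ also lay in the convex hull of a simplex of $z$ of diameter $D$, then $\delta(x)\le D$, and every vertex $a$ of that simplex would satisfy $m(a)\le22\varphi(D)$. This is excluded. Hence $\bar z$ misses $K$ and all these curves, so it has the same winding number $j$ about all points of $K$.

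Let $\Sigma$ be a fundamental cycle of a sphere enclosing $\overline\Omega\cup B$. By Lemma~\ref{lem:alexander}, $\bar z-j\Sigma=\partial v$ for a singular chain $v$ in $\R^n\setminus K$. Choose $N$ so large that each piece of $v$ has diameter less than $m_0/10$, where $m_0$ is the minimum of $m$ on that piece. On the piece we have $\delta<m/10\le0.11m_0$. The corresponding simplex of $P_Nv$ therefore has diameter at most $0.32m_0$, while $m\ge0.89m_0$ at its vertices. Thus $P_Nv$ is $m$-small.

It remains to compare $z$ with $P_N\bar z$. For a face $\sigma$ of a simplex of $z$, let $X_\sigma$ be the set of all $\hat x$ with $x$ in the convex hull of $\sigma$. This set lies within distance $2\diam\sigma$ of any vertex of $\sigma$, so every simplex with vertices in $X_\sigma$ is $m$-small. These simplices form an acyclic complex, which grows with $\sigma$ and contains both $\sigma$ and $P_N\bar\sigma$. By the acyclic carrier theorem \cite{Mu}, $z-P_N\bar z=\partial w$ with $w$ being $m$-small. Consequently
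\[
z-\partial(w+P_Nv)=jP_N\Sigma
\]
has no vertex in $B$, and $X$ is $(n-1,22\varphi)$-fillable.

$2)\Rightarrow1)$: Let $x_1,x_2\in\Omega$ and put $m(x)=\frac12\min_i|x-x_i|$. The restriction of $m$ to $X$ is a mesh. The set $K=\{m\le2\varphi(2\delta)\}$ is a compact subset of $\Omega$ containing $x_1$ and $x_2$. Suppose that these points lie in different components of $K$. Then a relatively open and closed subset of $K$ separates them. By Lemma~\ref{lem:alexander} there is a singular $(n-1)$-cycle $v$ in $\R^n\setminus K$ with different winding numbers about $x_1$ and $x_2$.

By compactness there is $\eps>0$ with $\varphi(2\delta+3\eps)<m/2$ on the support of $v$. Choose $N$ so that all pieces of $v$ have diameter at most $\eps$, and let $z=P_Nv$. If $x$ is a vertex of a piece, the corresponding simplex of $z$ has diameter at most $2\delta(x)+3\eps$, and $m(\hat x)>m(x)/2$. So $z$ is $(m,\varphi)$-small. The straight-line homotopy from the subdivided $v$ to $\bar z$ moves each point $x$ by at most $\delta(x)+2\eps<m(x)$, and hence avoids $x_1$ and $x_2$. Thus $\bar z$ also has different winding numbers about these points.

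By 2), $z=\partial w+z'$, where $w$ and $z'$ are $m$-small and all vertices of $z'$ are as far away as we please. The convex hull of an $m$-small simplex with a vertex $a$ lies in $B(a,m(a))$, so its distance from $\{x_1,x_2\}$ is at least $m(a)$. It follows that $\bar w$ misses $x_1$ and $x_2$, and that $\bar z'$ misses the segment between them. The two winding numbers of $\bar z$ are therefore equal, a contradiction.

So $x_1$ and $x_2$ lie in one component of $K$, and can be joined by a curve in the open set $\{m<3\varphi(2\delta)\}\supset K$. Hence $\Omega$ is $(0,6\varphi(2\,\cdot))$-John.

\emph{Invariance.} Let $f\colon X\to X'$ be $\eta$-quasisymmetric and let $X$ be $(n-1,c\,\mathrm{id})$-fillable. We show that $X'$ is $(n-1,c'\mathrm{id})$-fillable with $c'=3\eta(4c)$. Given a mesh $m'$ on $X'$, define
\[
m(a)=\inf\{\diam(\sigma\cup\{a\}):\ \sigma\text{ is a simplex of }X,\ f(\sigma)\text{ is not $m'$-small}\}.
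\]
This function is finite because $X'$ is unbounded, positive by continuity, and $1$-Lipschitz. By its definition, $f$ maps $m$-small simplices to $m'$-small ones.

We claim that $\tau$ is $(m,c\,\mathrm{id})$-small whenever $f(\tau)$ is $(m',c'\mathrm{id})$-small. Otherwise there are $a\in\tau$ and a simplex $\sigma\subset\overline B(a,2c\diam\tau)$ such that $f(\sigma)$ is not $m'$-small. Some $b\in\tau$ has $|a-b|\ge\frac12\diam\tau$, so
\[
f(\sigma)\subset\overline B\big(f(a),\eta(4c)\diam f(\tau)\big)\subset B\big(f(a),m'(f(a))/3\big).
\]
But every simplex in the last ball is $m'$-small, which proves the claim. Since $f^{-1}$ preserves boundedness, we can now transfer a small cycle from $X'$ to $X$, sweep it away there, and transfer the resulting chain back.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $q=p/(p-1)$ and $g=f^{-1}$, and let $\lambda,\lambda'$ be as in Lemma~\ref{lem:scale}. The construction below is symmetric in $(f,\lambda)$ and $(g,\lambda')$, so it suffices to prove (1)--(4).

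\subsubsection*{Extending $f$}
Fix a parameter $\eps\ge0$ and put $\delta_\eps=\max\{\delta,\eps\}$. Let $U=\{\delta_\eps>0\}$, so that $U=\Omega$ if $\eps=0$ and $U=\R^n$ otherwise. Choose a smooth $\chi\ge0$ supported in $B(0,\frac12)$ and equal to $1$ on $B(0,\frac14)$. For a locally bounded function $\phi$ on $U$ set
\[
\langle\phi\rangle(x)=\int_U\phi(z)\,\chi\Big(\frac{x-z}{\delta_\eps(z)}\Big)dz\Big/\int_U\chi\Big(\frac{x-z}{\delta_\eps(z)}\Big)dz,\qquad x\in U.
\]
Define smooth maps $F\colon U\to\R^n$ and $\rho\colon U\to(0,\infty)$ by
\[
F=\big\langle z\mapsto f(\hat z)\big\rangle,\qquad\rho=\big\langle z\mapsto\lambda(\hat z,\delta_\eps(z))\big\rangle .
\]
Only points $z$ with $\frac23\delta_\eps(x)\le\delta_\eps(z)\le2\delta_\eps(x)$ and $|\hat z-\hat x|\le4\delta_\eps(x)$ contribute. Hence Lemma~\ref{lem:scale} gives, uniformly in $\eps$,
\begin{equation}\label{eq:F}
\rho(x)\approx\lambda(\hat x,\delta_\eps(x)),\qquad|F(x)-f(\hat x)|\lesssim\rho(x),\qquad|DF|+|\nabla\rho|\lesssim\rho/\delta_\eps .
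\end{equation}
On $\{\delta>2\eps\}$ the maps $F$ and $\rho$ are the same as for the parameter $0$. The same construction applied to $g$ yields maps $G$ and $\rho'$.

We first show that every hole of $X$ corresponds to a hole of $X'$. This is a pointwise form of V\"ais\"al\"a's theorem on porous sets \cite{V87}.

\begin{lemma}\label{lem:hole}
Let $x\in\Omega$ and $R=\lambda(\hat x,\delta(x))$. There is $y\in\Omega'$ with $|y-f(\hat x)|\lesssim R$ and $\delta'(y)\approx R$.
\end{lemma}

\begin{proof}
Write $a=\hat x$ and $r=\delta(x)$. By Lemma~\ref{lem:scale} there is a constant $\Lambda\ge4$ such that $|g(b)-a|\ge3r$ for all $b\in X'$ with $|b-f(a)|\ge\Lambda R/2$. Suppose that $\delta'\le\vartheta R$ on $B=\overline B(f(a),\Lambda R)$, where $0<\vartheta<1$. It suffices to reach a contradiction when $\vartheta$ is a small constant.

Take $G$ with the parameter $\vartheta R$. By \eqref{eq:F} and \eqref{eq:inverse},
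\[
|G(y)-g(\hat y)|\lesssim\vartheta^\alpha r\qquad\text{for }y\in B .
\]
For small $\vartheta$ it follows that $x\notin G(B)$, that $G(f(a))\in B(a,2r)$, and that $G(\partial B)$ misses $B(a,2r)$. Since $x\in B(a,2r)$, the degree of $G|_B$ at $G(f(a))$ is zero.

On the other hand, if $y_1,y_2\in B$ and $|y_1-y_2|\ge\Lambda R$, then $|g(\hat y_1)-g(\hat y_2)|\gtrsim r$ by \eqref{eq:inverse}. Hence $G(y_1)\ne G(y_2)$ for small $\vartheta$. Thus
\[
z\mapsto G(f(a)+z)-G(f(a)-tz),\qquad0\le t\le1,
\]
has no zeros on $\{|z|=\Lambda R\}$. For $t=1$ this map is odd, so by Borsuk's theorem \cite[\S4]{De} the degree above is odd. This is a contradiction.
\end{proof}

For a nonnegative function $\phi$ on $\R^n$ put
\[
A_F\phi(x)=\Big(\frac{\rho(x)}{\delta_\eps(x)}\Big)^{n-1}\fint_{B(F(x),\rho(x))}\phi,\qquad x\in U,
\]
and define $A_G$ in the same way.

\begin{lemma}\label{lem:carleson}
We have $\|A_F\phi\|_{L^q(U)}\lesssim\|\phi\|_{L^q(\R^n)}$, uniformly in $\eps\ge0$. In case (a) this holds for every exponent in $(1,\infty]$.
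\end{lemma}

\begin{proof}
Choose a maximal set of points $x_i\in U$ such that the balls $B(x_i,r_i/10)$ are disjoint, where $r_i=\delta_\eps(x_i)$. Then the balls $B_i=B(x_i,r_i/4)$ cover $U$. Put $R_i=\lambda(\hat x_i,r_i)$. If $\delta(x_i)\le\eps$, let $B_i^*=B(f(\hat x_i),R_i)$. Otherwise let $B_i^*=B(y_i,\delta'(y_i)/2)$, where $y_i$ is the point that Lemma~\ref{lem:hole} assigns to $x_i$.

The balls $B_i^*$ have bounded overlap. To see this, suppose that two balls $B_i^*$ and $B_j^*$ of the same kind meet, with $R_j\le R_i$. Then $|f(\hat x_i)-f(\hat x_j)|\lesssim R_i$. For the first kind we have $r_i=r_j=\eps$. For the second kind $\delta'(y_i)\approx\delta'(y_j)$, so $R_i\approx R_j$, and $r_i\approx r_j$ by \eqref{eq:inverse}. In both cases \eqref{eq:inverse} gives $|x_i-x_j|\lesssim r_i$. The disjointness of the balls $B(x_i,r_i/10)$ now bounds the overlap.

By \eqref{eq:F}, we have $A_F\phi\lesssim(R_i/r_i)^{n-1}\inf_{B_i^*}M\phi$ on $B_i$. Moreover,
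\[
r_i^n(R_i/r_i)^{(n-1)q}\approx R_i^n\approx|B_i^*|,
\]
because $R_i=r_i$ in case (a) and $(n-1)q=n$ in case (b). Therefore
\[
\int_U(A_F\phi)^q\lesssim\sum_i\int_{B_i^*}(M\phi)^q\lesssim\int_{\R^n}\phi^q .
\]
The $L^\infty$ bound in case (a) is trivial.
\end{proof}

\subsubsection*{The operators}
Let $\xi$ be a random vector with a fixed smooth density, compactly supported in the unit ball, and let $\E$ denote expectation. Put $F_\xi=F+\rho\,\xi$. For a smooth form $\omega$ on $\R^n$ define
\[
F^\#\omega=\E\,F_\xi^*\omega .
\]
Define $G_\xi$ and $G^\#$ likewise. Then $dF^\#=F^\#d$, and \eqref{eq:F} gives
\begin{equation}\label{eq:pull}
|F^\#\omega|\lesssim A_F|\omega|
\end{equation}
for forms of degree $n-1$. In case (a) this holds in all degrees.

By Lemma~\ref{lem:scale}, $\lambda(a,r)\to0$ as $r\to0$, uniformly for $a$ in bounded sets. Also, as $a\to\infty$ with $r$ fixed, $|f(a)|\to\infty$ and $\lambda(a,r)=o(|f(a)|)$. Together with \eqref{eq:F} this has the following consequences.
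\begin{itemize}
\item[(S1)] For $\eps=0$, the operator $F^\#$ maps test forms on $\Omega'$ to test forms on $\Omega$. For $\eps>0$, it maps test forms on $\R^n$ to test forms on $\R^n$.
\item[(S2)] On forms supported in a fixed compact subset of $\Omega'$, all sufficiently small parameters $\eps\ge0$ give the same $F^\#$.
\end{itemize}

Taking $\eps=0$, we define $T$ and $S$ by
\begin{equation}\label{eq:T}
\int_{\Omega'}(Tu)\,\psi=\int_\Omega u\,F^\#\psi,\qquad\int_{\Omega}(Sv)\,\psi=\int_{\Omega'}v\,G^\#\psi,
\end{equation}
where $\psi$ runs over the test $n$-forms on $\Omega'$ and on $\Omega$, respectively. The substitution $y=F(x)+\rho(x)\xi$ shows that $T$ is an integral operator with a smooth kernel. For $y$ in a compact subset of $\Omega'$, this kernel vanishes unless $x$ lies in a compact subset of $\Omega$. So $Tu$ is smooth for every $u\in L^1_{\rm loc}(\Omega)$.

\subsubsection*{The homotopy}
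From now on $F$ and $\rho$ have the parameter $0$, unless we say otherwise, while $G$ and $\rho'$ have a parameter $\eps>0$. Thus $G$ is defined on all of $\R^n$.

We also regularize the identity. Let $\rho_0=c\langle\delta\rangle$ on $\Omega$, with the parameter $0$, and let $\rho_0=0$ on $X$. Here $c=c(n)$ is so small that $\rho_0$ is $\frac12$-Lipschitz. The maps $I_\xi(x)=x+\rho_0(x)\xi$ are $2$-bi-Lipschitz homeomorphisms of $\R^n$ fixing $X$, and they restrict to orientation-preserving diffeomorphisms of $\Omega$. Put $I^\#\omega=\E I_\xi^*\omega$.

Let $\xi_1,\xi_2,\xi_3$ be independent copies of $\xi$. For $x\in\Omega$ and $0\le t\le1$ set
\[
H(x,t)=(1-t)I_{\xi_1}(x)+t\,G_{\xi_3}(F_{\xi_2}(x)),\qquad h\omega=\E\int_0^1\iota_{\partial_t}H^*\omega\,dt .
\]
The homotopy formula reads
\begin{equation}\label{eq:homotopy}
F^\#G^\#\omega-I^\#\omega=dh\omega+hd\omega\qquad\text{on }\Omega .
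\end{equation}
The set $\Omega_\eps=\{x\in\Omega:\rho(x)>\eps\}$ is relatively compact in $\Omega$. The next lemma is the main estimate. It says that $h$ gains a full derivative.

\begin{lemma}\label{lem:key}
For every test $(n-1)$-form $\omega$ on $\R^n$ we have, uniformly in $\eps>0$,
\[
\|hd\omega\|_{L^q(\Omega_\eps)}\lesssim\|\omega\|_{L^q(\R^n)} .
\]
\end{lemma}

\begin{proof}
Both terms on the left of \eqref{eq:homotopy} are bounded in $L^q(\Omega)$, the first by \eqref{eq:pull} and Lemma~\ref{lem:carleson}, the second by a change of variables. So it suffices to estimate $dh\omega$. We shall find an exponent $1<q_0<q$, depending only on the data, such that
\begin{equation}\label{eq:pointwise}
|dh\omega|(x)\lesssim A_FA_GM|\omega|(x)+\big(M|\omega|^{q_0}(x)\big)^{1/q_0},\qquad x\in\Omega_\eps .
\end{equation}
Lemma~\ref{lem:carleson} and the maximal theorem then finish the proof.

Fix $x\in\Omega_\eps$. The estimates \eqref{eq:inverse}, \eqref{eq:F} and \eqref{eq:pointwise} are unchanged if the two copies of $\R^n$ are dilated separately. So we may assume that $\delta(x)=\rho(x)=1$, and then $\eps<1$. Let
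\[
B_1=B(x,\rho_0(x)),\qquad B_2=B(F(x),1),\qquad\ell=\rho'/\delta'_\eps .
\]
For $y\in B_2$ we have $|\hat y-f(\hat x)|\lesssim1$ and $\delta'_\eps(y)\lesssim1$. Hence \eqref{eq:inverse} and \eqref{eq:F} give
\begin{equation}\label{eq:near}
|G_\xi(y)-x|\lesssim1,\qquad|DG_\xi(y)|\lesssim\ell(y).
\end{equation}

Put $\Psi(z,y,t)=(1-t)z+tG_{\xi_3}(y)$ and consider the smooth $(n-2)$-form
\[
\kappa=\E\int_0^1\iota_{\partial_t}\Psi^*\omega\,dt
\]
on $\R^n\times\R^n$. Then $h\omega=\E(I_{\xi_1},F_{\xi_2})^*\kappa$, and so $dh\omega=\E(I_{\xi_1},F_{\xi_2})^*d\kappa$. At the point $x$, the differential of $(I_{\xi_1},F_{\xi_2})$ is an affine function of $(\xi_1,\xi_2)$ with bounded coefficients. Substitute $z=x+\rho_0(x)\xi_1$ and $y=F(x)+\xi_2$. Each coefficient of $dh\omega(x)$ becomes a sum of integrals of first derivatives of coefficients of $\kappa$, taken against functions in $C_c^\infty(B_1\times B_2)$ with bounded $C^1$-norms. Integration by parts yields
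\[
|dh\omega|(x)\lesssim\int_{B_1\times B_2}|\kappa| .
\]

Write $\tau=1-t$. On $B_1\times B_2$ we have $|\partial_t\Psi|\lesssim1$ and $|D_{z,y}\Psi|\lesssim\tau+\ell(y)$ by \eqref{eq:near}. For fixed $y$, $t$ and $\xi_3$, the map $z\mapsto\Psi(z,y,t)$ is a homothety of ratio $\tau$ taking $B_1$ into $B(G_{\xi_3}(y),C\tau)$. Setting $\omega_\tau(z)=\fint_{B(z,C\tau)}|\omega|$ and integrating first in $z$, we obtain
\begin{equation}\label{eq:integral}
|dh\omega|(x)\lesssim\int_0^1\int_{B_2}(\tau+\ell(y))^{n-2}\,\E\,\omega_\tau(G_\xi(y))\,dy\,d\tau .
\end{equation}
Since $\omega_\tau\le M|\omega|$, we also have, for every $\tau$,
\begin{equation}\label{eq:good}
\int_{B_2}\ell(y)^{n-1}\,\E\,\omega_\tau(G_\xi(y))\,dy\lesssim A_FA_GM|\omega|(x).
\end{equation}
In case (a), $\ell\approx1$, and \eqref{eq:pointwise} follows.

In case (b), let $0<\beta<1$ be a number to be chosen. Where $\ell(y)\ge\tau^{1-\beta}$, we have $(\tau+\ell)^{n-2}\lesssim\tau^{\beta-1}\ell^{n-1}$. By \eqref{eq:good}, this part of \eqref{eq:integral} is bounded by the first term of \eqref{eq:pointwise}. The remaining part is at most a constant times
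\begin{equation}\label{eq:bad}
\int_0^1\tau^{(1-\beta)(n-2)}\int\omega_\tau\,d\nu\;d\tau,
\end{equation}
where $\nu$ is the distribution of $G_\xi(y)$ when $y$ is uniform in $B_2$ and independent of $\xi$. By \eqref{eq:near}, $\nu$ is supported in $B(x,C)$. We claim that
\begin{equation}\label{eq:frostman}
\nu(B(z,t))\lesssim t^{\gamma},\qquad\gamma=n\alpha/2 .
\end{equation}

We may assume that $t<1$. If $\rho'(y)\ge\sqrt t$, the probability that $G_\xi(y)\in B(z,t)$ is at most $Ct^{n/2}$. Let $Y$ be the set of $y\in B_2$ such that $\rho'(y)<\sqrt t$ and $G_\xi(y)\in B(z,t)$ for some $|\xi|\le1$. For $y\in Y$, the estimates \eqref{eq:F} give
\[
\lambda'(\hat y,\delta'_\eps(y))\lesssim\sqrt t,\qquad|g(\hat y)-z|\lesssim\sqrt t .
\]
By \eqref{eq:inverse} and Lemma~\ref{lem:scale}(i), the first inequality implies $|y-\hat y|\lesssim t^{\alpha/2}$, and the second implies $|\hat y_1-\hat y_2|\lesssim t^{\alpha/2}$ for $y_1,y_2\in Y$. Thus $\diam Y\lesssim t^{\alpha/2}$, which proves \eqref{eq:frostman}.

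By H\"older's inequality, Fubini's theorem and \eqref{eq:frostman},
\[
\Big(\int\omega_\tau\,d\nu\Big)^{q_0}\lesssim\tau^{-n}\int_{B(x,C')}|\omega(z)|^{q_0}\,\nu(B(z,C\tau))\,dz\lesssim\tau^{\gamma-n}M|\omega|^{q_0}(x).
\]
So \eqref{eq:bad} is bounded by the second term of \eqref{eq:pointwise}, provided that
\[
(1-\beta)(n-2)+\frac{\gamma-n}{q_0}>-1 .
\]
For $\beta=0$ and $q_0=q=n/(n-1)$ the left side equals $-1+\gamma/q$. The inequality therefore holds for some $\beta>0$ and $1<q_0<q$ depending only on $n$ and $\alpha$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
(1) For a test $(n-1)$-form $\omega$ on $\Omega'$, \eqref{eq:T} and (S1) give
\[
\int_{\Omega'}d(Tu)\wedge\omega=-\int_\Omega u\,dF^\#\omega=\int_\Omega du\wedge F^\#\omega .
\]
By \eqref{eq:pull} and Lemma~\ref{lem:carleson}, the last integral is at most $C\|\nabla u\|_p\|\omega\|_q$ in absolute value.

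(4) Apply \eqref{eq:pull} and Lemma~\ref{lem:carleson} to the $n$-forms in \eqref{eq:T}, with the exponent conjugate to $s$.

(2) Let $v\in L^{1,p}(\R^n)$ extend $u$. For this step take $F$ with a parameter $\eps>0$, and define $w_\eps$ on $\R^n$ by $\int w_\eps\psi=\int v\,F^\#\psi$. The computation in (1) gives $\|\nabla w_\eps\|_p\lesssim\|\nabla v\|_p$. By (S2), $w_\eps=Tu$ on any given compact subset of $\Omega'$ once $\eps$ is small. Lemma~\ref{lem:limit} yields $[Tu]_p\lesssim\|\nabla v\|_p$.

(3) Let $u\in L^{1,p}(\Omega)$ and $Ju=\E(u\circ I_\xi^{-1})$. Then $\int(Ju)\psi=\int u\,I^\#\psi$ and $\|\nabla Ju\|_p\lesssim\|\nabla u\|_p$. For almost every $x$,
\[
|u(I_\xi(x))-u(x)|\le\rho_0(x)\int_0^1|\nabla u|(I_{t\xi}(x))\,dt,
\]
so a change of variables gives $\|(u-Ju)/\delta\|_p\lesssim\|\nabla u\|_p$. Cutting off near $X$ shows that $u-Ju\in W_0^{1,p}(\Omega)$. Extending by zero, we get
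\begin{equation}\label{eq:J}
[u-Ju]_p\lesssim\|\nabla u\|_p .
\end{equation}

Next, define a distribution $w_\eps$ on all of $\R^n$ by
\[
w_\eps(\psi)=-\int_{\Omega_\eps}du\wedge h\psi
\]
for test $n$-forms $\psi$. Lemma~\ref{lem:key} shows that $|w_\eps(d\omega)|\lesssim\|\nabla u\|_p\|\omega\|_q$ for every test $(n-1)$-form $\omega$ on $\R^n$. Hence $w_\eps$ is a function in $L^{1,p}(\R^n)$, and $\|\nabla w_\eps\|_p\lesssim\|\nabla u\|_p$.

Let $K\subset\Omega$ be compact. For $x\in\Omega\setminus\Omega_\eps$, the estimates \eqref{eq:F} and \eqref{eq:inverse} give
\[
|H(x,t)-\hat x|\lesssim\lambda'(f(\hat x),\eps),
\]
and the right side tends to $0$ uniformly as $\eps\to0$. So if $\eps$ is small and $\psi$ is supported in $K$, then $h\psi$ vanishes outside $\Omega_\eps$. Integrating by parts, and using \eqref{eq:homotopy}, (S2) for $G$, and \eqref{eq:T}, we find
\[
w_\eps(\psi)=\int_\Omega u\,dh\psi=\int_\Omega u\,(F^\#G^\#\psi-I^\#\psi)=\int_\Omega(STu-Ju)\,\psi .
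\]
Lemma~\ref{lem:limit} now gives $[STu-Ju]_p\lesssim\|\nabla u\|_p$. Together with \eqref{eq:J} this proves (3).

By (1) and (2), $T$ and $S$ act on the quotient spaces. By (3) and its symmetric counterpart, the induced maps are mutually inverse.
\end{proof}

\subsubsection*{Consequences}
By Theorem~\ref{thm:main}, every $u\in L^{1,p}(\Omega')$ can be written as
\begin{equation}\label{eq:split}
u=TSu+w|_{\Omega'},\qquad\|\nabla w\|_{L^p(\R^n)}+\|\nabla Su\|_{L^p(\Omega)}\lesssim\|\nabla u\|_{L^p(\Omega')} .
\end{equation}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:domains}}]
By symmetry it is enough to pass from $\Omega$ to $\Omega'$. Fix a ball $B\supset\Omega'$.

(1) If $\Omega$ is an extension domain, then $[TSu]_p\lesssim[Su]_p\le C\|\nabla Su\|_p$. So \eqref{eq:split} gives $[u]_p\le C'\|\nabla u\|_p$.

(2) Choose $c$ with $\|Su-c\|_s\le C\|\nabla Su\|_p$. Then $\|TSu-Tc\|_s\le C'\|\nabla u\|_p$ by Theorem~\ref{thm:main}(4), and $Tc$ is constant by Theorem~\ref{thm:main}(1). The term $w$ in \eqref{eq:split} is handled by the Sobolev--Poincar\'e inequality on $B$.

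(3) Recall that $\mu_k(\Omega)$ is the supremum, over subspaces $V\subset W^{1,2}(\Omega)$ of codimension at most $k$, of $\inf_{v\in V\setminus\{0\}}\|\nabla v\|_2^2/\|v\|_2^2$. We may assume that $\mu_k(\Omega)>0$. For $p=2$, take $w$ in \eqref{eq:split} to be the extension of least energy, which depends linearly on $u$. Impose $k$ suitable linear conditions on $Su$ and $k$ on $w|_B$. On the resulting subspace of $W^{1,2}(\Omega')$, of codimension at most $2k$, we have
\[
\|u\|_2\lesssim\|Su\|_{L^2(\Omega)}+\|w\|_{L^2(B)}\lesssim\big(\mu_k(\Omega)^{-1/2}+\mu_k(B)^{-1/2}\big)\|\nabla u\|_2 .
\]
Testing with functions supported in a ball inside $\Omega$ shows that $\mu_k(\Omega)\le Ck^{2/n}\le C'\mu_k(B)$, with constants independent of $k$. The inequality follows. Finally, the spectrum is discrete exactly when $\mu_k\to\infty$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:removable}}]
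In the second case put $p=n$. Take an open ball $B\supset E\cup f(E)$, and extend $f$ by the identity on $\R^n\setminus B$. The extended map distorts by a bounded factor all distances other than those within $E$. It is therefore bi-Lipschitz in the first case. In the second case it is power quasisymmetric, since $f|_E$ is bi-H\"older and $E$ has positive distance from $\R^n\setminus B$.

As $E$ is removable, $\Omega=B\setminus E$ is an extension domain. The proof of Corollary~\ref{cor:domains}(1) gives $[u]_p\le C\|\nabla u\|_p$ on the open set $\Omega'=B\setminus f(E)$. This forces $\Omega'$ to be connected, so it is an extension domain and $|\partial\Omega'|=0$. By invariance of domain $f(E)$ has no interior points. Hence $f(E)\subset\partial\Omega'$ has measure zero. Since every function in $W^{1,p}(B\setminus f(E))$ extends to $\R^n$, the set $f(E)$ is removable.
\end{proof}

\section*{Appendix}

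Lemma~\ref{lem:scale} is a version of the extension of power quasisymmetric maps to hyperbolic cones by Bonk and Schramm \cite{BS}. We include a direct proof.

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
Define
\[
\lambda(a,r)=\inf_{b\ne b'}|f(b)-f(b')|\Big(\frac{R}{|b-b'|}\Big)^{1/\alpha}\Big(\frac rR\Big)^{\alpha},\qquad R=r+|a-b|+|b-b'|,
\]
where $b,b'$ range over $X$. The logarithm of each term has derivative in $[\alpha,1/\alpha]$ with respect to $\log r$, and it is $(\alpha r)^{-1}$-Lipschitz in $a$. Once $\lambda$ is known to be positive, this gives (ii), (iii) and continuity.

To prove (i), and with it positivity, let $r=|a-a'|>0$. The choice $(b,b')=(a,a')$ shows that $\lambda(a,r)\lesssim|f(a)-f(a')|$. For arbitrary $b\ne b'$, the set $\{a,a',b,b'\}$ has diameter comparable to $R$. If $R'$ is the diameter of its image, then power quasisymmetry at $a$ and at $b$ gives
\[
|f(a)-f(a')|\lesssim(r/R)^\alpha R',\qquad R'\lesssim(R/|b-b'|)^{1/\alpha}|f(b)-f(b')| .
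\]
This is the reverse inequality.

Properties (i) and (ii) pass directly to $\lambda'$. For (iii), let $|f(a)-f(b)|\le t$ and $r=\lambda'(f(a),t)$. Then $|a-b|\lesssim r$, so $\lambda(b,r)\approx\lambda(a,r)=t$, and hence $\lambda'(f(b),t)\approx r$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} L. Ahlfors and A. Beurling, \emph{Conformal invariants and function-theoretic null-sets}, Acta Math. 83 (1950), 101--129.

\bibitem{BS} M. Bonk and O. Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000), 266--306.

\bibitem{BK} S. Buckley and P. Koskela, \emph{Sobolev--Poincar\'e implies John}, Math. Res. Lett. 2 (1995), 577--593.

\bibitem{De} K. Deimling, \emph{Nonlinear Functional Analysis}, Springer, 1985.

\bibitem{GRT} M. Garc\'ia-Bravo, T. Rajala and J. Takanen, \emph{A necessary condition for Sobolev extension domains in higher dimensions}, arXiv:2207.00541.

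\bibitem{GGGKN} P. Goldstein, Z. Grochulska, C.-Y. Guo, P. Koskela and D. Nandi, \emph{Characterizations of generalized John domains via homological bounded turning}, Colloq. Math.; first posted on arXiv in October 2017.

\bibitem{HKT} P. Haj\l asz, P. Koskela and H. Tuominen, \emph{Sobolev embeddings, extensions and measure density condition}, J. Funct. Anal. 254 (2008), 1217--1234.

\bibitem{He} J. Heinonen, \emph{Lectures on Analysis on Metric Spaces}, Springer, 2001.

\bibitem{HK} D. Herron and P. Koskela, \emph{Uniform, Sobolev extension and quasiconformal circle domains}, J. Anal. Math. 57 (1991), 172--202.

\bibitem{KRZ} P. Koskela, T. Rajala and Y. R.-Y. Zhang, \emph{A geometric characterization of planar Sobolev extension domains}, arXiv:1502.04139.

\bibitem{Mac} P. MacManus, \emph{The complement of a quasim\"obius sphere is uniform}, Ann. Acad. Sci. Fenn. Math. 21 (1996), 399--410.

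\bibitem{Mu} J. R. Munkres, \emph{Elements of Algebraic Topology}, Addison-Wesley, 1984.

\bibitem{NV} R. N\"akki and J. V\"ais\"al\"a, \emph{John disks}, Exposition. Math. 9 (1991), 3--43.

\bibitem{dR} G. de Rham, \emph{Differentiable Manifolds}, Springer, 1984.

\bibitem{Se} S. Semmes, \emph{Quasisymmetry, measure and a question of Heinonen}, Rev. Mat. Iberoamericana 12 (1996), 727--781.

\bibitem{V87} J. V\"ais\"al\"a, \emph{Porous sets and quasisymmetric maps}, Trans. Amer. Math. Soc. 299 (1987), 525--533.

\bibitem{V88} J. V\"ais\"al\"a, \emph{Uniform domains}, Tohoku Math. J. 40 (1988), 101--118.

\bibitem{V97} J. V\"ais\"al\"a, \emph{Metric duality in Euclidean spaces}, Math. Scand. 80 (1997), 249--288.

\bibitem{VG} S. K. Vodop'yanov and V. M. Gol'dshtein, \emph{Criteria for the removability of sets in spaces of $L^1_p$, quasiconformal and quasi-isometric mappings}, Siberian Math. J. 18 (1977), 35--50.

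\end{thebibliography}

\end{document}
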